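\documentclass[a4paper,UKenglish]{llncs}
\usepackage{amsmath,amssymb}

\spnewtheorem{redrule}{Reduction Rule}{\bfseries}{\itshape}
\spnewtheorem{invariant}{Invariant}{\bfseries}{\itshape}

\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\opt}{\mathsf{opt}}
\newcommand{\rev}[1]{\overline{#1}}

\title{On the Undirected Frank--Jord\'an Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
An instance of \textsc{Set Pair Cover} assigns requirements to pairs of disjoint vertex sets. The task is to find a smallest set of undirected edges that has the required number of edges between the two sets of every pair. For directed edges and crossing bisupermodular requirements, the problem was solved by Frank and Jord\'an (JCTB~'95). For undirected edges, V\'egh (SIDMA~'11) solved the special case of raising the vertex connectivity of a graph by one.

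We give a polynomial-time algorithm for covering an arbitrary symmetric crossing family of set pairs, that is, for all symmetric crossing bisupermodular requirements with values $0$ and $1$. The algorithm also handles vertex costs and degree bounds. As an application, the vertex connectivity among any set of terminals can be raised by one with a minimum number of new edges between terminals. For general values we show that the problem is $\mathsf{NP}$-hard and needs exponentially many evaluations of the requirement function. Finally, we prove that ordinary vertex-connectivity augmentation contains graphic matroid parity.
\end{abstract}

\section{Introduction}

A \emph{set pair} on a finite set $V$ is an ordered pair $X=(X^-,X^+)$ of disjoint nonempty subsets, its \emph{tail} and its \emph{head}. Its \emph{reverse} is $\rev X=(X^+,X^-)$. Two pairs are \emph{dependent} if their tails intersect and their heads intersect. Dependent pairs have a \emph{meet} and a \emph{join},
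\[
X\wedge Y=(X^-\cap Y^-,\,X^+\cup Y^+),\qquad X\vee Y=(X^-\cup Y^-,\,X^+\cap Y^+).
\]
A nonnegative integer function $p$ on set pairs is \emph{symmetric} if $p(X)=p(\rev X)$ for all $X$. It is \emph{crossing bisupermodular} if $p(X)+p(Y)\le p(X\wedge Y)+p(X\vee Y)$ whenever $X$ and $Y$ are dependent and $p(X),p(Y)>0$.

\begin{quote}
\textsc{Set Pair Cover}\\
\textbf{Instance:} A symmetric crossing bisupermodular function $p$ on the set pairs of $V$.\\
\textbf{Task:} Find a smallest multiset of undirected edges on $V$ with at least $p(X)$ edges between $X^-$ and $X^+$ for every $X$.
\end{quote}

The motivating example is to make a graph $k$-vertex-connected by adding few edges. There, two sets with no edge between them require $k-|V\setminus(X^-\cup X^+)|$ new edges, if this number is positive. If the graph is already $(k-1)$-connected, then all requirements are $0$ or $1$. A $\{0,1\}$-valued instance is the same as a \emph{symmetric crossing family}. Here, a family is \emph{crossing} if it contains the meet and the join of any two dependent members, and \emph{symmetric} if it is closed under reversal.

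\emph{\textbf{Related work.}} Frank and Jord\'an~\cite{FJ95} proved a min--max theorem for covering crossing bisupermodular functions by \emph{directed} edges, and used it to solve directed vertex-connectivity augmentation. Combinatorial algorithms followed~\cite{FV08,VB08}. Forgetting directions gives a factor $2$ approximation for the undirected problem. We know of no better published guarantee for arbitrary symmetric crossing families of set pairs.

Exact undirected results are known for special instances. If every pair with positive requirement is a bipartition of $V$, the problem was solved by Fleiner and Jord\'an~\cite{FlJ99} for families and by Bencz\'ur and Frank~\cite{BF99} for functions. Jackson and Jord\'an~\cite{JJ05} solved vertex-connectivity augmentation for every fixed $k$. V\'egh~\cite{V11} solved it for arbitrary $k$ when the input is $(k-1)$-connected, also with vertex costs. His proof uses properties of the minimum separators of a graph, and it leaves the abstract problem open; see also~\cite{V10}. Recent work deals with the $\mathsf{NP}$-hard variants in which edges have individual costs or may be unavailable~\cite{BN26,KT26}.

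\emph{\textbf{Our results.}} We prove that every symmetric crossing family can be covered optimally in polynomial time, even with vertex costs and upper bounds on the degrees (Theorem~\ref{thm:main}). The family is accessed through an oracle, which for graphs is a minimum cut computation. One consequence is that V\'egh's theorem extends from all vertices to an arbitrary set of terminals, with new edges between terminals (Corollary~\ref{cor:terminals}).

The algorithm looks only at \emph{slim} pairs, which contain no other member of the family. We show that a slim pair $K$ is of one of two kinds. Either all pairs that cross $K$ can be discarded without changing the optimum (Sec.~\ref{sec:rule}), or $K$ arises from a partition into at least four parts, all of whose bipartitions are in the family (Sec.~\ref{sec:clumps}). No slim pair from elsewhere crosses these bipartitions. After polynomially many steps, a matching computation gives the optimum (Sec.~\ref{sec:algorithm}).

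In contrast to both the directed case and the case of bipartitions, tractability does not extend from families to functions. We show that \textsc{Set Pair Cover} contains matroid parity for arbitrary matroids, so it is $\mathsf{NP}$-hard (Theorem~\ref{thm:hard}). We do not determine the complexity of vertex-connectivity augmentation for unrestricted inputs. We do show that it contains matroid parity for graphic matroids (Theorem~\ref{thm:graphic}).

\emph{\textbf{Techniques from earlier work.}} Discarding the pairs that cross a given pair, and repairing a cover by exchanging the ends of two edges, is the method of Frank and V\'egh~\cite{FV08}. For slim pairs in the directed setting see~\cite{V10}. V\'egh~\cite{V11} carried this method over to undirected graphs. From his work we take the idea of treating a partition, or clump, as one object, and the idea of finishing with a cover by symmetric chains, which rests on Fleiner~\cite{Fl97}. The new part is the dichotomy for slim pairs, which uses nothing beyond closure under reversal, meet and join.

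\section{Preliminaries}\label{sec:prelim}

Let $n=|V|$, and write $V(X)=X^-\cup X^+$. An arc $(u,v)$ \emph{covers} $X$ if $u\in X^-$ and $v\in X^+$. An edge $uv$ covers $X$ if $(u,v)$ or $(v,u)$ does. Thus two pairs are dependent exactly when some arc covers both; otherwise they are \emph{independent}. A \emph{cover} of a family is a multiset of edges that covers each member.

We use two orders on pairs. First, $X\preceq Y$ means $X^-\subseteq Y^-$ and $X^+\supseteq Y^+$. Chains and comparability refer to this order. Two pairs \emph{cross} if they are dependent and incomparable. Second, $X$ is \emph{contained} in $Y$ if $X^-\subseteq Y^-$ and $X^+\subseteq Y^+$. A member of a family is \emph{slim} if it contains no other member. An edge set that covers all slim members covers the whole family. The next facts follow directly from the definitions.

\begin{proposition}\label{prop:basic}
The following holds.
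\begin{enumerate}
\item Reversal reverses $\preceq$ and exchanges meet and join.
\item An arc that covers $X\wedge Y$ or $X\vee Y$ covers $X$ or $Y$. Hence the members of a crossing family that are covered by no arc of a given set form a crossing family.\label{item:residual}
\item If $X\preceq Z\preceq Y$, $u\in X^-$ and $v\in Y^+$, then $(u,v)$ covers $Z$.
\item A chain has at most $2n$ members.
\end{enumerate}
\end{proposition}

A crossing family $\F$ may have exponential size, so we access it by \emph{box queries}. A box is given by nonempty sets $P,Q$ and sets $P',Q'$. It consists of all pairs $X$ with $P\subseteq X^-\subseteq P'$ and $Q\subseteq X^+\subseteq Q'$. The members of $\F$ in a box are pairwise dependent and closed under meet. The query returns the $\preceq$-least of them, or reports that there is none.

Given degree bounds $b\colon V\to\mathbb N$ and costs $c\colon V\to\mathbb Q_{\ge0}$, a cover $F$ is \emph{feasible} if $\deg_F(v)\le b(v)$ for all $v$. Its cost is $\sum_v c(v)\deg_F(v)$. Let $\opt(\F)$ be the minimum cost of a feasible cover, or $\infty$ if none exists. For $b\equiv n$ and $c\equiv 1/2$ this is the minimum size of a cover.

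Our algorithm uses one external result.

\begin{proposition}[Edmonds and Johnson~\cite{EJ70}; see {\cite[Chapter 36]{S03}}]\label{prop:ej}
Let $A$ be an integer matrix in which the absolute values in each column sum to at most two. Then a linear function can be minimized in polynomial time over the integer solutions of $Ax=a$, subject to lower and upper bounds on the variables.
\end{proposition}

\section{Discarding the pairs that cross a slim pair}\label{sec:rule}

In this section and the next, $\F$ is a symmetric crossing family, and slimness refers to $\F$. We start with the basic property of slim pairs.

\begin{lemma}\label{lem:slim}
Let $K$ be slim, and let $X,Y\in\F$ both be dependent with $K$.
\begin{enumerate}
\item[(a)] If $X^-\cap Y^-=\emptyset$ and $X^+\cap Y^+\cap K^+\ne\emptyset$, then $K^+\subseteq X^+\cup Y^+$.
\item[(b)] If $X^+\cap Y^+=\emptyset$ and $X^-\cap Y^-\cap K^-\ne\emptyset$, then $K^-\subseteq X^-\cup Y^-$.
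\end{enumerate}
\end{lemma}

\begin{proof}
In (a), the pairs $X\vee K$ and $Y\vee K$ are dependent. Their meet is $(K^-,K^+\cap(X^+\cup Y^+))$. It belongs to $\F$ and is contained in $K$, so it equals $K$. Part (b) follows by reversing all three pairs.\qed
\end{proof}

Write $X\colon ab\,|\,cd$ if $a,b\in X^-$ and $c,d\in X^+$. The following configuration is the only obstacle to our reduction rule.

\begin{definition}[Quartet]
A \emph{quartet} of a slim pair $K$ consists of four vertices $x,x',y,y'$ and slim pairs $L,M$ such that
\begin{equation}\label{eq:quartet}
K\colon xx'\,|\,yy',\qquad L\colon xy\,|\,x'y',\qquad M\colon xy'\,|\,x'y.
\end{equation}
\end{definition}

\begin{redrule}\label{rule}
If $K$ is slim and has no quartet, replace $\F$ by the family $\F/K$ of those members that cross neither $K$ nor $\rev K$.
\end{redrule}

The family $\F/K$ is symmetric and contains $K$. We first check that it is crossing, and that box queries stay cheap after many applications of the rule.

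\begin{lemma}\label{lem:oracle}
Given a list of set pairs and a list of arcs, let $\F'$ consist of the members of $\F$ that cross no listed pair and are covered by no listed arc. Then $\F'$ is crossing. A box query to $\F'$ takes polynomial time and at most $2n+1$ box queries to $\F$.
\end{lemma}

\begin{proof}
Let $K$ be a listed pair. Suppose that $Z$ does not cross $K$, that $Z\not\preceq K$, and that $Z^-$ meets $K^-$. Then $Z\succeq K$ or $Z^+\cap K^+=\emptyset$. Any vertex $t\in Z^+$ tells us which:
\begin{equation}\label{eq:forced}
Z\succeq K\ \text{ if } t\in K^+,\qquad Z^+\cap K^+=\emptyset\ \text{ if } t\notin K^+.
\end{equation}

Let $X$ and $Y$ be dependent pairs that do not cross $K$. If one of them is $\preceq K$ or has its tail disjoint from $K^-$, then the same holds for $X\wedge Y$. Otherwise, apply \eqref{eq:forced} to both with the same $t\in X^+\cap Y^+$. Either conclusion passes to $X\wedge Y$. So the meet does not cross $K$, and by reversal neither does the join. With Proposition~\ref{prop:basic}(\ref{item:residual}), this shows that $\F'$ is crossing.

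To answer a query, fix $t\in Q$ and find the least member $X$ of $\F$ in the box. If there is none, or if $X\in\F'$, we are done. Otherwise, note that every $Z\in\F'$ in the box satisfies $Z\succeq X$. If a listed arc $(u,v)$ covers $X$, then $u\in Z^-$ and so $v\notin Z^+$. If $X$ crosses a listed pair $K$, then $Z$ satisfies \eqref{eq:forced}. In both cases we can shrink the box so that it loses $X$ and no member of $\F'$. We then repeat. The successive pairs $X$ form a chain, which bounds the number of queries.\qed
\end{proof}

\begin{lemma}\label{lem:safe}
Let $K$ be slim with no quartet. For every cover of $\F/K$ there is a cover of $\F$ with the same degrees. In particular, $\opt(\F/K)=\opt(\F)$.
\end{lemma}

\begin{proof}
Let $F$ cover $\F/K$. Given edges $xy,x'y'\in F$ with $x,x'\in K^-$ and $y,y'\in K^+$, a \emph{flip} replaces them by $xy'$ and $x'y$. This preserves all degrees. The result still covers $\F/K$. Indeed, if $(x,y)$ covers $X\in\F/K$, then $X$ is comparable with $K$. It is covered by $(x,y')$ if $X\preceq K$, and by $(x',y)$ if $X\succeq K$. The other three arcs are symmetric. We call a pair \emph{lost} if it is covered before the flip and uncovered after it.

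\emph{Choosing a flip.} Let $\HH\subseteq\F$ be a crossing family whose uncovered members are all dependent with $K$, and let $L\in\HH$ be uncovered. Among the uncovered members of $\HH$, choose a minimal $L_0$ and a maximal $L_1$ with $L_0\preceq L\preceq L_1$. The pairs $L_0\wedge K$ and $L_1\vee K$ are comparable with $K$ and independent of $\rev K$, so $F$ covers them. As $L_0$ and $L_1$ are uncovered, there are edges $xy,x'y'\in F$ with
\[
x\in K^-\cap L_0^-,\quad y\in K^+\setminus L_0^+,\quad x'\in K^-\setminus L_1^-,\quad y'\in K^+\cap L_1^+ .
\]
These four vertices are distinct. We flip the two edges, and the new edge $xy'$ covers $L$. We claim the following for every lost pair $M\in\HH$.
\begin{enumerate}
\item[(i)] If $(x,y)$ covers $M$, then $(y',x')$ covers $M$ and $x'\in L^+$.
\item[(ii)] If $(x',y')$ covers $M$, then $(y,x)$ covers $M$ and $y\in L^-$.
\end{enumerate}

For (i), we have $y'\notin M^+$ and $x'\notin M^-$ because $M$ is lost. Both $L_1$ and $M$ are dependent with $K$. Both tails contain $x\in K^-$, and neither contains $x'\in K^-$. By Lemma~\ref{lem:slim}(b) their heads intersect, so $N=L_1\vee M$ belongs to $\HH$. Since $y'\notin N^+$, we have $N\succ L_1$. By maximality of $L_1$, there is an edge $uv\in F$ with $u\in L_1^-\cup M^-$ and $v\in L_1^+\cap M^+$. It does not cover $L_1$, so $(u,v)$ covers $M$. As $M$ is lost, $uv$ is one of the two flipped edges. Now $x,y\notin L_1^+$ and $y'\notin M^+$, which leaves $(u,v)=(y',x')$. In particular $x'\in L_1^+\subseteq L^+$. Statement (ii) is statement (i) with all pairs reversed; it uses Lemma~\ref{lem:slim}(a) and the minimality of $L_0$.

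\emph{First phase.} Let $\HH_1$ consist of the members of $\F$ that are independent of $\rev K$. These are the members covered by no arc from $K^+$ to $K^-$, so $\HH_1$ is crossing. An uncovered member of $\HH_1$ is not in $\F/K$, so it is dependent with $K$. Hence we may choose a flip as above with $\HH=\HH_1$. A lost member of $\HH_1$ would be covered by $(x,y)$ or $(x',y')$. By (i) and (ii) it would also be covered by an arc from $K^+$ to $K^-$, which is impossible. Thus repeated flips cover all of $\HH_1$.

\emph{Second phase.} While $\HH_1$ is covered, every uncovered pair is dependent with $\rev K$ and, by symmetry, with $K$. So we may take $\HH=\F$ and any uncovered slim pair $L$. Let $M$ be lost. Then $\rev M$ is lost too, and applying (i) and (ii) to both gives, after possibly reversing $M$,
\[
M\colon xy'\,|\,x'y\qquad\text{and}\qquad L\colon xy\,|\,x'y'.
\]
Neither $M$ nor $\rev M$ lies in $\HH_1$, so $\HH_1$ stays covered. Moreover, $M$ is not slim, as $K$ has no quartet. Each flip therefore lowers the number of uncovered slim pairs, and we end with a cover of $\F$.\qed
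\end{proof}

\section{Slim pairs with a quartet}\label{sec:clumps}

We now describe the slim pairs to which Rule~\ref{rule} does not apply.

\begin{lemma}\label{lem:support}
In a quartet, $V(K)=V(L)=V(M)$.
\end{lemma}

\begin{proof}
The arc $(x,y')$ covers both $K\wedge M$ and $L$, and the arc $(y,y')$ covers both $\rev M$ and $L$. The tails of $K\wedge M$ and $\rev M$ are disjoint. Lemma~\ref{lem:slim}(a), applied to the slim pair $L$, gives $L^+\subseteq K^+\cup V(M)$.

We used only that three slim pairs split four vertices in the three possible ways. We may therefore reverse or permute the pairs, renaming the vertices as needed. Reversing $K$ gives $L^+\subseteq K^-\cup V(M)$, and hence $L^+\subseteq V(M)$. Reversing $L$ gives $L^-\subseteq V(M)$. Permuting the pairs gives the remaining inclusions.\qed
\end{proof}

For disjoint nonempty sets $V_1,\dots,V_t$ and $\emptyset\ne J\subsetneq[t]$, let $V_J=\bigcup_{j\in J}V_j$ and $X_J=(V_J,V_{[t]\setminus J})$. We write $X_i$ for $X_{\{i\}}$.

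\begin{definition}[Clump]
Disjoint nonempty sets $V_1,\dots,V_t$ with $t\ge4$ are the \emph{parts} of a \emph{clump} if all pairs $X_J$ belong to $\F$. The pair $X_J$ is \emph{inner} if $2\le|J|\le t-2$. A pair $L\in\F$ \emph{splits} $V_\ell$ if there are $i,j$ such that $i,j,\ell$ are distinct, $L^-$ meets $V_i$ and $V_\ell$, and $L^+$ meets $V_j$ and $V_\ell$. A clump is \emph{full} if it has a slim inner pair and no member of $\F$ splits a part.
\end{definition}

\begin{lemma}\label{lem:split}
Consider a clump with a slim inner pair, and let $i,j,\ell$ be distinct. If $L\in\F$ is covered by an arc from $V_i$ to $V_j$, then $V_\ell\subseteq V(L)$. If both $A=L^-\cap V_\ell$ and $B=L^+\cap V_\ell$ are nonempty, then replacing $V_\ell$ by $A$ and $B$ gives a clump.
\end{lemma}

\begin{proof}
Let $I=[t]\setminus\{\ell\}$. For $\emptyset\ne J\subsetneq I$, put $J'=I\setminus J$ and $Y_J=(V_J\cup A,V_{J'}\cup B)$. Suppose that $Z\in\F$ has $Z^-\cap V_\ell=A$ and $Z^+\cap V_\ell=B$, and is covered by an arc from $V_J$ to $V_{J'}$. Then
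\[
Y_J=(Z\vee X_J)\wedge X_{J\cup\{\ell\}}\in\F .
\]
Taking $Z=L$ shows $Y_{\{i\}}\in\F$. Taking $Z=Y_J$ shows that membership passes from $J$ to its nonempty subsets and to its supersets other than $I$. Since $|I|\ge3$, these steps connect all nonempty proper subsets of $I$. Thus every $Y_J$ is in $\F$, and so is
\[
Y_J\wedge\rev{Y_{J'}}=(V_J,\;V_{J'}\cup A\cup B).
\]
Up to reversal, the slim inner pair has the form $(V_J,V_{J'}\cup V_\ell)$. This forces $A\cup B=V_\ell$.

If $A$ and $B$ are nonempty, then $Y_J$ and $Y_{J'}$ are dependent, with meet $(A,V_I\cup B)$ and join $(V_I\cup A,B)$. Up to reversal, these two pairs and the pairs $Y_J$ are all the bipartitions of the new parts that separate $A$ from $B$.\qed
\end{proof}

\begin{lemma}\label{lem:find}
Given a slim pair $K$, we can in polynomial time either conclude that $K$ has no quartet or find a full clump in which $K$ is inner.
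\end{lemma}

\begin{proof}
Let $U=V(K)$. Suppose that $L,M\in\F$, not necessarily slim, satisfy \eqref{eq:quartet} and $V(L)=U$. Put
\[
V_1=K^-\cap L^-,\quad V_2=K^-\cap L^+,\quad V_3=K^+\cap L^-,\quad V_4=K^+\cap L^+ .
\]
These sets partition $U$ and contain $x,x',y,y'$, respectively. They form a clump. Indeed, each $X_i$ is the meet of $K$ or $\rev K$ with $L$ or $\rev L$. Further, $X_{\{1,2\}}=K$, $X_{\{1,3\}}=L$, and
\[
X_{\{1,4\}}=\bigl(((M\vee X_1)\vee X_4)\wedge\rev{X_2}\bigr)\wedge\rev{X_3}.
\]
Each operation here is applied to dependent pairs, because every intermediate pair has $x,y'$ in its tail and $x',y$ in its head.

For all choices of distinct $x,x'\in K^-$ and $y,y'\in K^+$, the algorithm asks two box queries for pairs $L,M$ that satisfy \eqref{eq:quartet} and $V(L),V(M)\subseteq U$. If both exist and $V(L)=U$, it has found a clump with inner pair $K$.

This happens whenever $K$ has a quartet. By Lemma~\ref{lem:support} and the construction above, the four vertices of the quartet lie in different parts of a clump on $U$ with inner pair $K$. Both queries for these vertices succeed, and Lemma~\ref{lem:split} shows that the returned pair $L$ has every part inside $V(L)$.

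Once we have a clump, we test whether some pair splits a part, using $O(n^4)$ queries with $|P|=|Q|=2$. If so, we refine the clump by Lemma~\ref{lem:split}, and $K$ remains inner. After fewer than $n$ refinements the clump is full.\qed
\end{proof}

\begin{lemma}\label{lem:full}
In a full clump, every inner pair is slim. Moreover, if a slim pair $L$ is covered by an arc from $V_i$ to $V_j$ with $i\ne j$, then $L$ is inner, or $L\preceq X_i$, or $L\succeq\rev{X_j}$.
\end{lemma}

\begin{proof}
Let $L$ be any member of $\F$ covered by an arc $(u,v)\in V_i\times V_j$. By Lemma~\ref{lem:split} and fullness, every part other than $V_i,V_j$ lies entirely in $L^-$ or entirely in $L^+$.

Suppose that both sides receive such a part. The same argument, applied to an arc between two of these parts, gives $V_i\subseteq L^-$ and $V_j\subseteq L^+$. So $L$ contains an inner pair, and equals it if $L$ is slim. Every member contained in an inner pair falls under this case, which shows that inner pairs are slim.

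Now let $L$ be slim, and suppose that all other parts lie in $L^-$. Pick one of them, $V_h$. An arc from $V_h$ to $v$ shows that $V_i\subseteq L^-$ as well. Lemma~\ref{lem:slim}(a), applied to $L$ and the pairs $X_i,X_h$, gives $L^+\subseteq V_1\cup\dots\cup V_t$. Hence $L^+\subseteq V_j$, and $L\succeq\rev{X_j}$. If all other parts lie in $L^+$, reversal gives $L\preceq X_i$.\qed
\end{proof}

For $i\in J$ and $j\notin J$ we have $X_i\preceq X_J\preceq\rev{X_j}$. So Lemma~\ref{lem:full} implies that \emph{a slim pair crossing some pair of a full clump is an inner pair of that clump}.

\section{Polynomial-time algorithm for crossing families}\label{sec:algorithm}

We first compute the value $\opt(\F)$. The algorithm keeps a subfamily $\F'$, a set $\K$ of pairs, and a set $\C$ of clumps. Initially $\F'=\F$ and $\K=\C=\emptyset$.

\begin{invariant}\label{inv}
The family $\F'$ is symmetric and crossing, and $\opt(\F')=\opt(\F)$. The set $\K$ is symmetric, and its members are slim in $\F'$ and cross no member of $\F'$. The clumps in $\C$ are full clumps of $\F'$, and no two share an inner pair.
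\end{invariant}

Call the members of $\K$ and all pairs $X_J$ of the clumps in $\C$ the \emph{stored} pairs. Covering the pairs of a clump means connecting its parts. Let $\PP$ consist of $\K$ and the pairs $X_i,\rev{X_i}$ of all clumps in $\C$.

\begin{lemma}\label{lem:chain}
The members of $\PP$ covered by an arc $(u,v)$ form a chain. If $u$ and $v$ lie in different parts $V_i$ and $V_j$ of a clump in $\C$, then $X_i\prec\rev{X_j}$ are consecutive in this chain, and different clumps give different steps of the chain. Consequently, $|\PP|\le2n^3$ and $|\C|\le2n^3$.
\end{lemma}

\begin{proof}
Fix a clump with $u\in V_i$, $v\in V_j$ and $i\ne j$. Call a pair covered by $(u,v)$ \emph{outer} if it is $\preceq X_i$ or $\succeq\rev{X_j}$. Outer pairs are closed under meet and join. We show that every member of $\PP$ covered by $(u,v)$ is outer.

The fixed clump contributes only $X_i$ and $\rev{X_j}$. A member of $\K$ is not inner, since every inner pair crosses another one, so Lemma~\ref{lem:full} applies to it. Now consider another clump, with pairs $Y_J$, that has $u$ in part $a$ and $v$ in part $a'\ne a$. Its inner pairs are slim and are not inner in the fixed clump, so those covered by $(u,v)$ are outer. For two further indices $h,h'$ we have
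\[
Y_a=Y_{\{a,h\}}\wedge Y_{\{a,h'\}},\qquad \rev{Y_{a'}}=\rev{Y_{\{a',h\}}}\vee\rev{Y_{\{a',h'\}}},
\]
so these two pairs are outer too. Also, the outer pair $Y_{\{a,h\}}$ lies strictly between them, so $(Y_a,\rev{Y_{a'}})\ne(X_i,\rev{X_j})$.

Thus $X_i$ and $\rev{X_j}$ are comparable with every member of $\PP$ covered by $(u,v)$, and no such member lies strictly between them. Dependent members of $\K$ are comparable as well, since they do not cross. The size bounds follow because there are fewer than $n^2$ arcs, each with a chain of at most $2n$ members.\qed
\end{proof}

\begin{lemma}\label{lem:ip}
In polynomial time we can find a cheapest feasible cover of the stored pairs, or decide that there is none.
\end{lemma}

\begin{proof}
We use the following integer variables.
\begin{itemize}
\item $f_X=f_{\rev X}\ge1$, one variable for each set $\{X,\rev X\}\subseteq\PP$.
\item $w_{XY}\ge0$ for each unordered $\{X,Y\}\subseteq\PP$ with $X\prec\rev Y$. This condition is symmetric and implies $X\ne Y$.
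\item $e_{X,v}\ge0$ for $X\in\PP$ and $v\in X^+$, and $s_v\ge0$ for $v\in V$.
\item $g_{C,i}\ge1$ for each clump $C\in\C$ and each of its $t_C$ parts.
\end{itemize}
Write $X^C_i$ for the pair $X_i$ of $C$. We minimize $\sum_{X,v}c(v)e_{X,v}$ subject to
\begin{align}
\sum_v e_{X,v}+\sum_Y w_{XY}+\sum_{(C,i)\colon X^C_i=X}g_{C,i}&=f_X &&(X\in\PP),\label{eq:node}\\
\sum_i g_{C,i}&=2(t_C-1) &&(C\in\C),\label{eq:tree}\\
\sum_X e_{X,v}+s_v&=b(v) &&(v\in V).\label{eq:degree}
\end{align}
Each variable occurs in at most two equations, with coefficients $\pm1$, so Proposition~\ref{prop:ej} applies.

\emph{From covers to solutions.} Let $F$ be a feasible cover, and delete the edges that cover no member of $\PP$. Orient each remaining edge as $(u,v)$, and let $Z_1\prec\dots\prec Z_m$ be its chain. Starting from zero, add one to each $f_{Z_a}$, to each $w_{Z_a\rev{Z_{a+1}}}$ with $a<m$, and to $e_{\rev{Z_1},u}$ and $e_{Z_m,v}$. Then \eqref{eq:node} holds and all $f_X$ are positive. Next, for each clump $C$, choose edges of $F$ that form a spanning tree on its parts. By Lemma~\ref{lem:chain}, a tree edge between parts $i$ and $j$ contributed a unit to $w_{X^C_iX^C_j}$, and no other clump claims this unit. Remove it and add one to both $g_{C,i}$ and $g_{C,j}$. Now \eqref{eq:tree} holds too, and the slacks $s_v$ give \eqref{eq:degree}. The objective value is at most the cost of $F$.

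\emph{From solutions to covers.} By \eqref{eq:tree}, for each clump there is a tree on $[t_C]$ with degrees $g_{C,i}$. Build a multigraph on $\PP$. It has $f_X$ red edges between $X$ and $\rev X$, and $w_{XY}$ blue edges between $X$ and $Y$. It has a further blue edge between $X^C_i$ and $X^C_j$ for each tree edge $ij$. Finally, attach $e_{X,v}$ blue half-edges with label $v$ to $X$.

By \eqref{eq:node}, the red and blue degrees agree at each node, so the multigraph decomposes into alternating trails. If a trail uses a red edge from $\rev Z$ to $Z$, and next one from $\rev{Z'}$ to $Z'$, then $Z\prec Z'$. So no trail is closed. Each trail yields a chain $Z_1\prec\dots\prec Z_m$, and its two half-edges have labels $u\in Z_1^-$ and $v\in Z_m^+$. Let $F$ contain the edge $uv$ for each trail. This edge covers the whole chain, and all $f_X\ge1$, so $F$ covers $\PP$. If the trail uses the blue edge of a tree edge $ij$, then $uv$ joins parts $i$ and $j$ of that clump. Hence $F$ connects the parts of each clump. It is feasible by \eqref{eq:degree}, and its cost is the objective value.\qed
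\end{proof}

A round of the algorithm has four steps.
\begin{enumerate}
\item Compute a cheapest feasible cover $F$ of the stored pairs. If there is none, return $\infty$.
\item If $F$ covers $\F'$, return its cost.
\item Otherwise, find a slim pair $K$ of $\F'$ that $F$ does not cover.
\item Apply Lemma~\ref{lem:find} to $K$ and $\F'$. If it finds a clump, add the clump to $\C$. If not, replace $\F'$ by $\F'/K$ and add $K,\rev K$ to $\K$.
\end{enumerate}

\begin{lemma}\label{lem:inv}
Invariant~\ref{inv} holds after every round.
\end{lemma}

\begin{proof}
Since $K$ is uncovered, neither $K$ nor $\rev K$ is stored.

Suppose that we pass to $\F'/K$. By Lemmas~\ref{lem:oracle} and~\ref{lem:safe}, this is a symmetric crossing family with the same optimum. Neither $K$ nor $\rev K$ crosses a stored pair, by the invariant for $\K$ and by Lemma~\ref{lem:full} for the clumps. So all stored pairs survive. Slim pairs stay slim and full clumps stay full in a subfamily that retains their pairs.

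Suppose that we add a clump. We must show that it shares no inner pair with an old clump $C$. An inner pair $X_J$ crosses $X_{\{i,j\}}$ whenever $i\in J$ and $j\notin J$, so the inner pairs of the new clump are connected under crossing. They are all slim. If one of them were inner in $C$, then by Lemma~\ref{lem:full} all of them would be. This includes $K$, which is not stored.\qed
\end{proof}

\begin{theorem}\label{thm:main}
Given a symmetric crossing family of set pairs by box queries, together with degree bounds and nonnegative vertex costs, we can in polynomial time find a cheapest feasible cover or decide that none exists. In particular, a cover with the minimum number of edges can be found in polynomial time.
\end{theorem}

\begin{proof}
\emph{Correctness.} The stored pairs belong to $\F'$. So Step~1 gives a lower bound on $\opt(\F')=\opt(\F)$, and this bound is attained when the algorithm stops.

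\emph{Runtime.} Every round but the last enlarges $\K$ or $\C$, so there are $O(n^3)$ rounds by Lemma~\ref{lem:chain}. The family $\F'$ consists of the members of $\F$ that cross no member of $\K$. Lemma~\ref{lem:oracle} therefore provides box queries to $\F'$ and to its members not covered by $F$. Trying all singletons $P,Q$ finds an uncovered pair $X$ if there is one. To make it slim, we repeatedly look for a member contained in $X$ that misses a vertex of $V(X)$. Each search takes $O(n^3)$ queries, and the member found is again uncovered.

\emph{Finding a cover.} Assume that $\F\ne\emptyset$ and $\opt(\F)<\infty$. Try every edge $uv$ that covers some member and has $b(u),b(v)\ge1$. Delete the members it covers, lower $b(u)$ and $b(v)$ by one, and compute the optimum of the remaining symmetric crossing family. For some edge the optimum drops by exactly $c(u)+c(v)$. Keep that edge and continue with the remaining instance. No edge is kept twice, so there are fewer than $n^2$ such steps.\qed
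\end{proof}

In the following application, parallel edges are allowed and count as different paths.

\begin{corollary}\label{cor:terminals}
Let $G$ be a graph and $T\subseteq V(G)$, and suppose that any two vertices of $T$ are joined by $k-1$ internally disjoint paths. In polynomial time we can find a minimum number of new edges with both ends in $T$ that raises this number to $k$. The same holds with vertex costs and bounds on the number of new edges at each terminal.
\end{corollary}

\begin{proof}
For a set pair $X$ on $V(G)$, let $\psi(X)$ be $|V(G)\setminus V(X)|$ plus the number of edges of $G$ that cover $X$. By Menger's theorem, the maximum number of internally disjoint $s$--$t$ paths is the minimum of $\psi$ over the pairs covered by $(s,t)$. Call $X$ \emph{tight} if both its sides meet $T$ and $\psi(X)=k-1$. The new edges must cover exactly the family of traces $(X^-\cap T,X^+\cap T)$ of tight pairs.

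This family is symmetric. If two tight pairs have dependent traces, then their meet and join have terminals on both sides. The inequality $\psi(X)+\psi(Y)\ge\psi(X\wedge Y)+\psi(X\vee Y)$ shows that both are tight. So the family is crossing.

For box queries, split each vertex $v$ into $v_{\rm in}$ and $v_{\rm out}$. Add an arc $(v_{\rm in},v_{\rm out})$ of capacity one and an opposite arc of infinite capacity. Each edge $uv$ gives unit arcs $(u_{\rm out},v_{\rm in})$ and $(v_{\rm out},u_{\rm in})$. The source side $Z$ of a finite cut defines the sets $X^-=\{v: v_{\rm out}\in Z\}$ and $X^+=\{v: v_{\rm in}\notin Z\}$, and the cut has capacity $\psi(X)$. A box fixes the sides of some nodes. If the minimum cut under these constraints has capacity $k-1$, then its smallest source side gives the answer. Otherwise the box contains no member.\qed
\end{proof}

For $T=V(G)$ and $|T|>k$ this recovers the algorithmic result of V\'egh~\cite{V11}.

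\section{Lower bound for general requirements}\label{sec:hard}

In matroid parity we are given a matroid with rank function $\rho$ on a set $E$ that is partitioned into two-element \emph{lines} $\{e,e'\}$. We seek the largest number $\nu$ of lines with independent union. The hard matroids below are the standard ones~\cite{JK82,L81}; see also~\cite{So14}.

\begin{theorem}\label{thm:hard}
\textsc{Set Pair Cover} is $\mathsf{NP}$-hard for a class of functions that have polynomial-size descriptions and can be evaluated in polynomial time. A deterministic algorithm that only evaluates $p$ needs $2^{\Omega(n)}$ evaluations to compute the optimum.
\end{theorem}

\begin{proof}
\emph{Construction.} Given an instance of matroid parity, let $V=E\cup\{h\}$ with a new vertex $h$. For nonempty $A\subseteq E$ and for $e\in E$ with partner $e'$, put
\[
N_A=(A,\{h\}),\quad p(N_A)=|A|-\rho(A),\qquad S_e=(\{e\},\{e',h\}),\quad p(S_e)=1 .
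\]
Reversed pairs get the same values, and all other pairs get zero.

We check the bisupermodular inequality, up to reversing both pairs. For dependent $N_A$ and $N_B$ it is the submodularity of $\rho$. The pair $N_A$ is independent of every $\rev{N_B}$ and every $\rev{S_e}$. If it is dependent with $S_e$, then $S_e\preceq N_A$. Distinct pairs $S_e,S_f$ are independent. Finally, $S_e$ and $\rev{S_f}$ are dependent only if $f=e'$, and then they are comparable. For comparable pairs the inequality is trivial.

\emph{Correctness.} We show that the optimum is $|E|-\nu$. Given a solution, let $I$ be the set of elements with no edge to $h$. The requirement of $N_I$ shows that $I$ is independent in the matroid. For $e\in I$, the requirement of $S_e$ forces the edge $ee'$. Thus a line inside $I$ accounts for at least one edge, and every other line for at least two. The solution therefore has at least $|E|-\nu$ edges.

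Conversely, let $I$ be an independent union of $\nu$ lines. Take the edge $ee'$ for each of these lines and the edge $eh$ for each $e\notin I$. All $S_e$ are covered, and $N_A$ receives $|A\setminus I|\ge|A|-\rho(A)$ edges.

\emph{Hard instances.} Let $\mathcal A$ be a family of $q$-subsets of a set $W$, where $2\le q<|W|$. Let $E=W\times\{1,2\}$, with lines $\{w\}\times\{1,2\}$. Put $\rho(Z\times\{1,2\})=2q-1$ for each $q$-set $Z\notin\mathcal A$, and $\rho(A)=\min\{|A|,2q\}$ for all other sets $A$. Two exceptional sets share at most $2q-2$ elements, so this is the rank function of a sparse paving matroid. We have $\nu=q$ exactly when $\mathcal A\ne\emptyset$. Taking the $q$-cliques of a graph for $\mathcal A$ proves $\mathsf{NP}$-hardness.

For the second statement let $|W|=2q$, so that $n=4q+1$. The functions $p$ for $\mathcal A=\emptyset$ and $\mathcal A=\{Z\}$ have different optima, but they differ only on $N_{Z\times\{1,2\}}$ and its reverse. Hence $\binom{2q}{q}$ evaluations are needed when $\mathcal A=\emptyset$.\qed
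\end{proof}

For graphic matroids, the same reduction can be realized by the separators of a graph.

\begin{theorem}\label{thm:graphic}
Given a loopless graph $H=(U,E)$ whose $m\ge2$ edges are partitioned into lines, we can construct in polynomial time a graph $G$ on $2m+|U|$ vertices such that the minimum number of new edges that make $G$ $(m+1)$-connected is $m-\nu$. Here $\nu$ is the largest number of lines whose union is a forest.
\end{theorem}

\begin{proof}
\emph{Construction.} Let $B=\{h_e: e\in E\}$ and $V(G)=E\cup B\cup U$. Make $B\cup U$ a clique. Join each $e\in E$ to its two ends in $U$ and to all other elements of $E$ except its partner. Put $r=m+|U|-1$. A supergraph of $G$ on the same vertices is $(m+1)$-connected exactly when every set pair $(A,A')$ with no edge between its sides has $|A|+|A'|\le r$. For $A\subseteq E$, let $U(A)$ be the set of ends of the edges in $A$.

\emph{Correctness.} Given a solution, let $I$ be the set of elements with no new edge to $B\cup U$. For nonempty $A\subseteq I$, the pair $(A,B\cup(U\setminus U(A)))$ gives $|A|\le|U(A)|-1$. So $I$ is a forest. Every $e\in E$ has $r$ non-neighbors in $G$ and thus needs a new edge. For $e\in I$ this edge must be $ee'$. As in the previous proof, there are at least $m-\nu$ new edges.

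Conversely, let $I$ be a forest made of $\nu$ lines. Add $ee'$ for these lines and $eh_e$ for every $e\notin I$. Let $(A,A')$ have no edge between its sides. As $B\cup U$ is a clique, we may assume $A\subseteq E$. If $A'$ meets $E$, then $A$ is a single element, which has only $r-1$ non-neighbors left. Otherwise $|A'|\le m-|A\setminus I|+|U|-|U(A)|$, and
\[
|A|+|A'|\le m+|U|+|A\cap I|-|U(A)|\le r
\]
because $A\cap I$ is a forest on $U(A)$.\qed
\end{proof}

\section{Conclusion}

The undirected Frank--Jord\'an problem is solvable in polynomial time for symmetric crossing families and is $\mathsf{NP}$-hard for symmetric crossing bisupermodular functions. For families, the only structure that cannot be uncrossed is a partition whose parts must be connected, and this costs one extra equation in a matching problem. For functions, a single hub vertex already encodes an arbitrary matroid.

The complexity of making an arbitrary graph $k$-connected, with $k$ part of the input, remains open. Theorem~\ref{thm:graphic} gives no hardness for it, since graphic matroid parity is solvable in polynomial time~\cite{L81}. Theorems~\ref{thm:hard} and~\ref{thm:graphic} do show that a polynomial-time algorithm would have to use more than bisupermodularity, and that it would solve graphic matroid parity as a special case. It would also be interesting to decide whether \textsc{Set Pair Cover} stays tractable when the requirements are bounded by a constant larger than one.

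\end{document}
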